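\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\numberwithin{equation}{section}

\newcommand{\CI}{\mathcal{CI}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Proj}{Proj}

\title{Complete intersection currents on algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lehmann and Xiao showed that every class in the interior of the movable cone of curves is the $(n-1)$st positive power of a divisor class. We study the corresponding question for cycles and currents. On any polarized manifold, we prove that the weak limits of $c$th powers of K\"ahler forms in the given class form a convex set. On $\PP^n$ this set is the closure of the set of effective real cycles of codimension $c$ and degree one. For $c=n-1$ it contains every closed positive current of degree one. In particular, the $(n-1)$st power of any balanced metric on $\PP^n$ is a weak limit of $(n-1)$st powers of K\"ahler metrics.
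\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. Complete intersections are very special curves on $X$, but numerically they account for all movable curves. By \cite{BDPP13}, complete intersections on birational models generate the movable cone. Lehmann and Xiao \cite{LX19} removed the need to take sums: every interior class equals $\langle L^{n-1}\rangle$ for a single big and movable divisor class $L$. They deduced that complete intersections compute the weighted mobility of every big curve class. The duality underlying these results has recently been extended to compact K\"ahler manifolds by Tosatti \cite{Tos26}.

A numerical class does not record where a subvariety lies. In this paper we ask whether complete intersections also account for the subvarieties themselves, in any dimension. We measure position using the weak topology of currents.

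\begin{defn}
Let $L$ be an ample line bundle on $X$ and let $0\le k\le n-1$. The set $\CI_k(L)$ of \emph{complete intersection currents} is the weak closure of
\[
\{\omega^{n-k} \mid \omega \text{ is a K\"ahler form in } c_1(L)\}.
\]
\end{defn}

No convex hull is taken in this definition. Our main theorem computes this set on projective space.

\begin{thrm}\label{main}
Let $X=\PP^n$ with $n\geq 2$, and let $L=\OO(1)$. Then:
\begin{enumerate}
\item For every $k$, the set $\CI_k(L)$ is the weak closure of the set of effective real $k$-cycles of degree one.
\item The set $\CI_1(L)$ consists of all closed positive currents of bidimension $(1,1)$ and degree one.
\end{enumerate}
\end{thrm}

To put (2) in context, recall from \cite{Mic82} that a strictly positive $(n-1,n-1)$-form $T$ has a unique Hermitian root $\omega$ with $\omega^{n-1}=T$. When $T$ is closed, $\omega$ is called balanced. For $n\ge 3$ a balanced metric is rarely K\"ahler, so the equation $\omega^{n-1}=T$ for a K\"ahler form is overdetermined. By Theorem \ref{main} it can always be solved approximately in the weak topology. The map $\omega\mapsto\omega^{n-1}$ was studied on cohomology classes by Fu and Xiao \cite{FX14}.

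\begin{exmple}\label{skew}
Consider the skew lines $\ell_1=\{x=y=0\}$ and $\ell_2=\{z=w=0\}$ in $\PP^3$. Their union is disconnected, so it is not even a set-theoretic complete intersection. However, the surfaces $xz=0$ and $zy^q+xw^q=0$ meet in the cycle
\[
q(\ell_1+\ell_2)+2\{x=z=0\}.
\]
The connecting line carries a negligible share of the degree as $q\to\infty$.
\end{exmple}

\subsection{Convexity}

The mechanism of Example \ref{skew} is available on every variety.

\begin{thrm}\label{convex}
Let $L$ be an ample line bundle on a smooth projective variety $X$ of dimension $n$, and set $c=n-k$. Then $\CI_k(L)$ is convex. It coincides with the weak closure of each of the following sets:
\begin{enumerate}
\item the products $\omega_1\wedge\dots\wedge\omega_c$ of K\"ahler forms in $c_1(L)$;
\item the currents $m^{-c}[D_1\cap\dots\cap D_c]$, where $m\geq 1$ and the divisors $D_i\in|mL|$ are smooth and meet transversally.
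\end{enumerate}
\end{thrm}

Thus the approximation in Theorem \ref{main} can also be made by smooth complete intersections of hypersurfaces of equal degree. The approximation of powers of a curvature form by complete intersections is known; see Coman and Marinescu \cite{CM13}. The new point in Theorem \ref{convex} is the convexity. It is important that the class is fixed, since the cone of complete intersection classes need not be convex \cite{LX16}.

The first part of Theorem \ref{main} comes from a purely algebraic statement.

\begin{thrm}\label{algebraic}
Let $Z$ be a non-zero effective cycle of codimension $c\geq 1$ in $\PP^n$, over any algebraically closed field, and let $\epsilon>0$. There are hypersurfaces $D_1,\dots,D_c$ meeting properly and a positive integer $m$ such that
\[
D_1\cdots D_c=mZ+R,
\]
where $R$ is effective and $\deg R\le\epsilon\deg(D_1\cdots D_c)$.
\end{thrm}

The proof combines two classical devices. One is the description of a space curve by a cone and a monoid, due to Cayley and Halphen. The other is the use of high powers and the conductor to descend functions from a normalization, as in the theorem of Cowsik and Nori \cite{CN78}.

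\subsection{Approximation of currents}

Demailly \cite{Dem82} asked whether every closed strongly positive current whose class is a real combination of Hodge classes is a limit of effective real cycles. He treated the case of divisors, which was later refined by Duval and Sibony \cite{DS95}. Counterexamples were found by Babaee and Huh \cite{BH17} and by Adiprasito and Babaee \cite{AB19}; these have dimension and codimension at least two. For curves in $\PP^n$, Theorem \ref{main}(2) gives more than Demailly's question asks, since the approximating curves may be taken to be complete intersections. In every dimension, Theorem \ref{main}(1) turns the question on $\PP^n$ into one about K\"ahler potentials. Its dual form is the following.

\begin{cor}\label{dual}
For every continuous real $(k,k)$-form $\theta$ on $\PP^n$ with $k\leq n-1$,
\[
\inf_Z\frac{1}{\deg Z}\int_Z\theta=\inf_\omega\int_{\PP^n}\theta\wedge\omega^{n-k},
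\]
where $Z$ ranges over $k$-dimensional subvarieties and $\omega$ over K\"ahler forms in $c_1(\OO(1))$.
\end{cor}

There is also a local statement, which may be compared with Lelong's work \cite{Lel83} on the discontinuity of the Monge--Amp\`ere operator.

\begin{cor}\label{local}
Let $T$ be a smooth closed positive $(n-1,n-1)$-form near the closed unit ball of $\mathbb{C}^n$, $n\geq 2$. Then there are smooth strictly plurisubharmonic functions $u_j$ on the ball with $(dd^cu_j)^{n-1}\to T$ weakly.
\end{cor}

To prove Theorem \ref{main}(2), we first use Federer's polyhedral approximation theorem to replace a current by a closed real surface of small $\bar\partial$-energy. Donaldson \cite{Don93} and Gournay \cite{Gou12} correct approximate solutions of related equations by grafting on bubbles. We instead replace each homogeneous coordinate of the surface by a closed positive form on a ruled surface, and intersect these forms.

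\subsection{Limitations}

Theorem \ref{main} does not extend verbatim to other varieties, even those of Picard rank one.

\begin{exmple}
Let $\ell$ be a line with normal bundle $\OO(-1)^{\oplus2}$ on a smooth quintic threefold, and let $L=\OO(1)$. The cycle $5\ell$ has class $L^2$, but it does not lie in $\CI_1(L)$. Indeed, suppose that $\omega_j^2\to5[\ell]$, and let $\phi$ be the blow-up of $\ell$, with exceptional divisor $E$. A subsequence of $\phi^*\omega_j^2$ converges to a non-zero closed positive current supported on $E$, of class $\phi^*L^2$. Since $\OO_E(-E)$ is ample, $\OO(E)$ has a metric of negative curvature near $E$. This gives $E\cdot\phi^*L^2<0$, whereas this number is zero.
\end{exmple}

One could still hope that on any $X$, every smooth closed positive $(n-1,n-1)$-form with class in $N_1(X)$ is a limit of effective real curves. We have not been able to decide this. We also do not address the mobility conjecture stated in \cite{LX19}.

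\subsection{Outline of paper}

Section \ref{prelim} recalls the approximation results that we use. In Section \ref{aci} we prove a gluing lemma for complete intersections and deduce Theorem \ref{convex}. Section \ref{proj} proves Theorem \ref{algebraic} and the first part of Theorem \ref{main}. Section \ref{currents} proves the second part.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$, so that $dd^c\log|f|^2=[\dv f]$. The Fubini--Study form is $\FS=dd^c\log|z|^2$, and lengths and areas on $\PP^n$ are measured in the associated metric. The degree of a closed positive current $T$ of bidimension $(k,k)$ on $(X,L)$ is $\{T\}\cdot L^k$. The closed positive currents of a given degree form a compact metrizable convex set in the weak topology.

\subsection{K\"ahler forms and complete intersections}

The next two lemmas are standard.

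\begin{lem}\label{average}
Let $\Omega_1,\dots,\Omega_p$ be K\"ahler forms with rational classes on a projective manifold. Then $\Omega_1\wedge\dots\wedge\Omega_p$ is a uniform limit of forms of the type
\[
m^{-p}\int[D_1\cap\dots\cap D_p]\,d\lambda(D_1,\dots,D_p).
\]
Here $D_i$ varies in a very ample linear system of class $m\{\Omega_i\}$, and $\lambda$ is a smooth probability measure on the product of these systems.
\end{lem}

\begin{proof}
By Tian's theorem \cite{Tia90}, $\Omega_i$ is a uniform limit of forms $m^{-1}\iota_{i,m}^*\FS$, where the $\iota_{i,m}$ are projective embeddings. By the Crofton formula, a wedge product of pullbacks of Fubini--Study forms is the average of the intersections of independently chosen hyperplane sections.
\end{proof}

\begin{lem}\label{king}
Let $s_1,\dots,s_c$ be holomorphic functions whose common zero set has codimension $c$. If plurisubharmonic functions $u_j$ are smooth and decrease to $\log\sum|s_i|^2$, then $(dd^cu_j)^c$ converges weakly to the intersection cycle $[\dv s_1\cdots\dv s_c]$.
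\end{lem}

\begin{proof}
The unbounded locus of $u=\log\sum|s_i|^2$ has codimension $c$. Hence $(dd^cu)^c$ is defined and is the limit of $(dd^cu_j)^c$, by \cite[Chapter III, \S4]{Dem}. It equals the intersection cycle by King's formula \cite[Chapter III, \S8]{Dem}.
\end{proof}

\subsection{Polyhedral approximation}

We denote the mass of a real current by $\mathbf{M}$.

\begin{thrm}[see {\cite[4.2.24]{Fed69}}]\label{federer}
Let $T$ be a normal current in $\mathbb{R}^N$ supported in the interior of a compact set $K$. There are real polyhedral chains $P_j$ supported in $K$ such that $P_j\to T$ weakly and
\[
\limsup_{j\to\infty}\big(\mathbf{M}(P_j)+\mathbf{M}(\partial P_j)\big)\le\mathbf{M}(T)+\mathbf{M}(\partial T).
\]
\end{thrm}

If $\partial T=0$, the lower semicontinuity of mass gives $\mathbf{M}(P_j)\to\mathbf{M}(T)$ and $\mathbf{M}(\partial P_j)\to0$.

\section{Asymptotic complete intersections}\label{aci}

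Throughout this section $L$ is an ample line bundle on a smooth projective variety $X$, and $c=n-k$. Until Section \ref{passing} the ground field may be any algebraically closed field.

\subsection{The gluing lemma}

We give the space of real $k$-cycles the norm
\[
\Big\|\sum a_iZ_i\Big\|=\sum|a_i|\,(L^k\cdot Z_i),
\]
where the $Z_i$ are distinct irreducible subvarieties.

\begin{defn}
A \emph{normalized complete intersection} of dimension $k$ is a cycle
\[
\frac{D_1\cdots D_c}{m_1\cdots m_c},
\]
where $D_i\in|m_iL|$ and $D_1\cap\dots\cap D_j$ has codimension $j$ for each $j$. We let $\mathcal{A}_k$ denote the closure of the set of these cycles in the normed space of real $k$-cycles. In particular $\mathcal{A}_n=\{[X]\}$.
\end{defn}

\begin{defn}
Let $Y\subset X$ be an irreducible subvariety of dimension $k+1$, with normalization $\nu:Y^\nu\to Y$. An \emph{$L$-section} of $Y$ is a cycle $m^{-1}\nu_*\dv(\sigma)$, where $m\ge1$ and $\sigma$ is a non-zero element of $H^0(Y^\nu,m\nu^*L)$.
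\end{defn}

Every $L$-section of $Y$ has norm $\|Y\|$. Multiplying powers of sections shows that the $L$-sections of $Y$ are closed under rational convex combinations. The key lemma says that $L$-sections can be chosen independently on different components, with no compatibility along their intersections.

\begin{lem}\label{glue}
Let $W=\sum_{i\in I} a_iY_i\in\mathcal{A}_{k+1}$, where $a_i>0$ and the $Y_i$ are irreducible but not necessarily distinct. Let $Z_i$ be an $L$-section of $Y_i$. Then $\sum_{i\in I} a_iZ_i\in\mathcal{A}_k$.
\end{lem}

\begin{proof}
We may assume that the $Y_i$ are distinct. Indeed, we can group the terms with the same $Y_i$ and approximate the resulting convex combination of $L$-sections by a rational one, since $\mathcal{A}_k$ is closed.

Fix $\epsilon>0$ and choose a normalized complete intersection $W'$ with $\|W'-W\|<\epsilon$. For small $\epsilon$ every $Y_i$ occurs in $W'$, so that $W'=\sum_{j\in J}a'_jY_j$ with $I\subset J$ and $a'_j>0$. For $j\notin I$ choose any $L$-section $Z_j$ of $Y_j$. After taking powers, we may assume that all the $Z_j$ are defined by sections of the same multiple $mL$.

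Let $V=\bigcup_{j\in J}Y_j$ with its reduced structure. Its normalization $\nu:V^\nu\to V$ is the disjoint union of the $Y_j^\nu$. Our sections therefore form a single element $\sigma\in H^0(V^\nu,m\nu^*L)$. Let $\mathfrak{c}\subset\OO_V$ be the conductor, that is, the annihilator of $\nu_*\OO_{V^\nu}/\OO_V$. It is also an ideal of $\nu_*\OO_{V^\nu}$, and it is the unit ideal at every generic point of $V$. Choose $e$ so that $\mathfrak{c}\otimes\OO(eL)$ is globally generated, and let $t$ be a section of this sheaf which vanishes identically on no $Y_j$. For every $q\geq 1$ we have
\[
t\sigma^q\in H^0\big(V,\mathfrak{c}\otimes\OO((e+qm)L)\big)\subset H^0\big(V,(e+qm)L\big).
\]
For large $q$ this section extends to $X$ by Serre vanishing. The resulting divisor $D_q\in|(e+qm)L|$ contains no $Y_j$, and
\[
D_q\cdot Y_j=\dv(t|_{Y_j})+qmZ_j.
\]
The normalized complete intersections $(e+qm)^{-1}D_q\cdot W'$ thus converge in norm to $\sum_J a'_jZ_j$. Finally,
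\[
\Big\|\sum_{j\in J}a'_jZ_j-\sum_{i\in I}a_iZ_i\Big\|\le\|W'-W\|<\epsilon. \qedhere
\]
\end{proof}

\begin{prop}\label{Aconvex}
The set $\mathcal{A}_k$ is convex.
\end{prop}

\begin{proof}
We use descending induction on $k$, the case $k=n$ being trivial. It suffices to consider two normalized complete intersections $Z=m^{-1}D\cdot W$ and $Z'=(m')^{-1}D'\cdot W'$, where $W$ and $W'$ are normalized complete intersections of dimension $k+1$. For $0<\lambda<1$ we have $\lambda W+(1-\lambda)W'\in\mathcal{A}_{k+1}$ by induction. Apply Lemma \ref{glue}, using the $L$-section $m^{-1}D\cdot Y$ for each component $Y$ of $W$ and the $L$-section $(m')^{-1}D'\cdot Y'$ for each component $Y'$ of $W'$. This gives $\lambda Z+(1-\lambda)Z'\in\mathcal{A}_k$.
\end{proof}

\subsection{Passing to currents}\label{passing}

\begin{proof}[Proof of Theorem \ref{convex}]
Let $\mathcal{B}$ be the weak closure of the set of normalized complete intersections of dimension $k$. Convergence in norm implies weak convergence, so $\mathcal{B}$ is also the weak closure of $\mathcal{A}_k$. It is compact, and it is convex by Proposition \ref{Aconvex}. Hence it contains all averages of its elements. By Lemma \ref{average} it contains the products in (1). In particular $\CI_k(L)\subset\mathcal{B}$.

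Conversely, let $Z$ be a normalized complete intersection. Replacing the divisors by multiples does not change $Z$, so we may assume that they are defined by sections $s_1,\dots,s_c$ of one very ample multiple $mL$. Let $e^{-\varphi}$ be a smooth metric on $L$ with positive curvature. For $\delta>0$ the local expression
\[
\omega_\delta=\frac1m\,dd^c\log\Big(\sum_i|s_i|^2+\delta e^{m\varphi}\Big)
\]
defines a K\"ahler form in $c_1(L)$. By Lemma \ref{king}, $\omega_\delta^c\to Z$ as $\delta\to0$. Thus $\CI_k(L)=\mathcal{B}$, and this set is the closure of (1).

By Bertini's theorem, a general small perturbation of the $s_i$ defines a complete intersection as in (2). Proper intersections vary continuously as currents, so the set (2) is dense in $\mathcal{B}$.
\end{proof}

We record for later use that $\CI_k(L)$ is the weak closure of $\mathcal{A}_k$.

\section{Projective space}\label{proj}

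In this section $X=\PP^n$ and $L=\OO(1)$. The special feature of projective space is that every subvariety is proportional to an $L$-section of a cone.

\begin{lem}\label{cone}
Let $Z\subset\PP^n$ be irreducible of dimension $k\le n-1$. There are an irreducible subvariety $Y$ of dimension $k+1$ and a positive integer $e$ such that $e^{-1}Z$ is an $L$-section of $Y$.
\end{lem}

\begin{proof}
Choose coordinates with $o=[1:0:\dots:0]\notin Z$. Let $A$ be the homogeneous coordinate ring of $Z$, and let $R\subset A$ be the subring generated by $z_1,\dots,z_n$. Since $o\notin Z$, the ring $A=R[z_0]$ is finite over $R$. The cone over $Z$ with vertex $o$ is $Y=\Proj R[t]$, where $t$ is a variable of degree one. Its normalization is $\Proj R^\nu[t]$, where $R^\nu$ is the normalization of $R$.

Let $P(t)=t^e+p_1t^{e-1}+\dots+p_e$ be the minimal polynomial of $z_0\in A$ over the fraction field of $R$. Since $z_0$ is homogeneous and integral over $R$, each $p_j$ lies in $R^\nu$ and is homogeneous of degree $j$. Thus $P$ is a section of $e\nu^*L$ on $Y^\nu$. Its zero scheme is the $\Proj$ of
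\[
R^\nu[t]/(P)\cong R^\nu[z_0].
\]
This is a domain, finite over $A$ and with the same fraction field. Hence $\nu_*\dv(P)=Z$.
\end{proof}

\begin{prop}\label{all}
On $\PP^n$, the set $\mathcal{A}_k$ consists of all effective real $k$-cycles of degree one.
\end{prop}

\begin{proof}
Elements of $\mathcal{A}_k$ are effective and have degree one. For the converse we use descending induction, the case $k=n$ being trivial. Let $Z=\sum a_iZ_i$ have degree one, with $a_i>0$. Choose $Y_i$ and $e_i$ for $Z_i$ as in Lemma \ref{cone}. Then $e_i\deg Y_i=\deg Z_i$, so $W=\sum a_ie_iY_i$ has degree one. By induction $W\in\mathcal{A}_{k+1}$. Lemma \ref{glue} gives $Z=\sum a_ie_i(e_i^{-1}Z_i)\in\mathcal{A}_k$.
\end{proof}

Since $\CI_k(L)$ is the weak closure of $\mathcal{A}_k$, this proves Theorem \ref{main}(1). Corollary \ref{dual} follows, because both of its sides equal the minimum of $\langle T,\theta\rangle$ over $T\in\CI_k(L)$.

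\begin{proof}[Proof of Theorem \ref{algebraic}]
Choose a rational number $\lambda\in(0,1)$ with $1-\lambda\le\epsilon$. The cycle $Z$ has finitely many components, so Proposition \ref{all} gives a normalized complete intersection with
\[
\frac{D_1\cdots D_c}{m_1\cdots m_c}\ge\lambda\frac{Z}{\deg Z}.
\]
Replace $D_1$ by a multiple so that $m=\lambda m_1\cdots m_c/\deg Z$ is an integer. Then $R=D_1\cdots D_c-mZ$ is effective of degree $(1-\lambda)m_1\cdots m_c$.
\end{proof}

\section{Comparison with positive currents}\label{currents}

It remains to prove the second part of Theorem \ref{main}, which we restate.

\begin{thrm}\label{main2}
Every closed positive current $T$ of bidimension $(1,1)$ and degree one on $\PP^n$ lies in $\CI_1(\OO(1))$.
\end{thrm}

\subsection{Surfaces of small $\bar\partial$-energy}

Let $f:\Sigma\to\PP^n$ be a smooth map from a compact connected Riemann surface. Write $df=\partial f+\bar\partial f$ for the decomposition into complex linear and antilinear parts. For any real $(1,1)$-form $\gamma$ we have
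\[
f^*\gamma=(\partial f)^*\gamma+(\bar\partial f)^*\gamma.
\]
If $\gamma\ge0$, the first term is non-negative and the second is non-positive. Set
\[
e'=(\partial f)^*\FS,\qquad e''=-(\bar\partial f)^*\FS,
\]
and put $E(f)=\int_\Sigma(e'+e'')$ and $E''(f)=\int_\Sigma e''$. Then $E(f)=\frac12\int|df|^2$ is the Dirichlet energy, and
\begin{equation}\label{energy}
\int_\Sigma f^*\FS=E(f)-2E''(f).
\end{equation}

\begin{lem}\label{surfaces}
Let $T$ be as in Theorem \ref{main2}. There are smooth maps $f_j:\Sigma_j\to\PP^n$ from compact connected Riemann surfaces, and positive integers $m_j$, such that
\[
m_j^{-1}f_{j*}[\Sigma_j]\to T,\qquad m_j^{-1}E(f_j)\to1,\qquad m_j^{-1}E''(f_j)\to0.
\]
\end{lem}

\begin{proof}
By Wirtinger's theorem $\mathbf{M}(T)=\langle T,\FS\rangle=1$. Embed $\PP^n$ isometrically in some $\mathbb{R}^N$. Fix $\delta>0$, and let $K$ be a compact tubular neighborhood on which the nearest point retraction $\varrho:K\to\PP^n$ satisfies $\|d\varrho\|\le1+\delta$. Theorem \ref{federer} gives a polyhedral chain $P$ in $K$, as close to $T$ as we wish, with $\mathbf{M}(P)<1+\delta$ and $\mathbf{M}(\partial P)<\delta$. Write $P=\sum a_i\tau_i$, where $a_i>0$ and the $\tau_i$ are distinct oriented triangles of a simplicial complex. After a small perturbation the $a_i$ are rational. Let $m$ be a common denominator.

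Take $ma_i$ copies of each $\tau_i$. Over each edge of the complex, glue oppositely oriented sides in pairs for as long as possible. We obtain a compact oriented surface mapping to $K$, whose boundary has length $m\mathbf{M}(\partial P)$. Compose this map with $\varrho$. Since $\PP^n$ is compact and simply connected, there is a constant $C$ such that every Lipschitz loop of length $l$ bounds a Lipschitz disc of area at most $Cl$. Cap off the boundary circles with such discs. Then join the components by tubes which are mapped to arcs and so have no area. The result is a Lipschitz map $f$ from a closed connected oriented surface $\Sigma$, with
\begin{gather*}
m^{-1}\mathrm{Area}(f)\le(1+\delta)^3+C\delta(1+\delta),\\
\mathbf{M}\big(m^{-1}f_*[\Sigma]-\varrho_*P\big)\le C\delta(1+\delta).
\end{gather*}
Approximating $f$ uniformly and in $W^{1,2}$, we may take it to be smooth. This changes its area and its current arbitrarily little.

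Let $g$ be the metric of $\PP^n$ and let $g_0$ be any metric on $\Sigma$. Give $\Sigma$ the complex structure defined by $f^*g+\delta'g_0$, for $\delta'>0$. Then $E(f)$ is at most the area of this metric, which tends to $\mathrm{Area}(f)$ as $\delta'\to0$. Letting all the errors tend to zero, we obtain maps with $m_j^{-1}f_{j*}[\Sigma_j]\to T$ and $\limsup m_j^{-1}E(f_j)\le1$. Since $m_j^{-1}\int f_j^*\FS\to1$, the remaining assertions follow from \eqref{energy}.
\end{proof}

\subsection{From real surfaces to algebraic curves}

We first fix some notation. Let $M$ be a Hermitian holomorphic line bundle with Chern connection $\nabla=\nabla'+\nabla''$ and Chern form $c_1(M)$. For an $M$-valued $(1,0)$-form $\xi$ we put $q(\xi)=\frac{i}{2\pi}\xi\wedge\bar\xi\ge0$, using the metric to pair the coefficients. For a $(0,1)$-form $b$ we put $q(b)=q(\bar b)$. Set $\Delta=\frac{i}{2\pi}\nabla'\nabla''$. Every smooth section $\zeta$ satisfies
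\begin{equation}\label{bochner}
dd^c|\zeta|^2=q(\nabla'\zeta)+q(\nabla''\zeta)-|\zeta|^2c_1(M)+2\operatorname{Re}\langle\Delta\zeta,\zeta\rangle.
\end{equation}
On a compact Riemann surface, integration by parts gives $\int\langle\Delta\zeta,\zeta\rangle=-\int q(\nabla''\zeta)$, and therefore
\begin{equation}\label{parts}
\int q(\nabla'\zeta)=\int q(\nabla''\zeta)+\int|\zeta|^2c_1(M).
\end{equation}
For sections of $M^{\oplus(n+1)}$ we sum over the components.

The next proposition transfers an inequality from algebraic curves to real surfaces. Its constant does not depend on the genus or the complex structure of the surface.

\begin{prop}\label{transfer}
Let $\gamma$ be a smooth semipositive $(1,1)$-form on $\PP^n$ such that $\int_Z\gamma\le\deg Z$ for every irreducible curve $Z$. For every $\epsilon>0$ there is a $\delta>0$ with the following property. If $f:\Sigma\to\PP^n$ is a smooth map from a compact connected Riemann surface and $E''(f)\le\delta E(f)$, then
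\[
\int_\Sigma f^*\gamma\le(1+\epsilon)E(f).
\]
\end{prop}

\begin{proof}
Write $E=E(f)$ and $E''=E''(f)$. We may assume that $E>0$ and $\delta\leq 1$. Fix $r\in(0,1)$ with $(1+\sqrt{n+1})\sqrt r\le\frac12$. Below, $C$ denotes constants depending only on $n$ and $\gamma$.

Let $M=f^*\OO(1)$, with the pulled back metric and connection. Since $\Sigma$ is a curve, $\nabla''$ is a holomorphic structure on $M$. Its Chern connection is $\nabla$, and $c_1(M)=e'-e''$. The homogeneous coordinates pull back to a smooth section $s=(s_0,\dots,s_n)$ of $M^{\oplus(n+1)}$. On $\PP^n$ the coordinate section $z$ is holomorphic with $|z|=1$, so $q(\nabla'z)=\FS$ by \eqref{bochner}. Hence
\[
|s|=1,\qquad q(\nabla's)=e',\qquad q(\nabla''s)=e''.
\]

\smallskip\noindent\textbf{Step 1: regularizing the coordinates.}
Choose a smooth area form $\mu\ge e'+e''$ with $\int\mu\le2E$. The operator $-\Delta+\mu$ is elliptic and positive, so there is a smooth section $t=(t_0,\dots,t_n)$ with $-\Delta t+\mu t=\mu s$. This section minimizes $\int q(\nabla''t)+\int|t-s|^2\mu$. Comparing with $s$ gives
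\begin{equation}\label{est1}
\int q(\nabla''t)+\int|t-s|^2\mu\le E''.
\end{equation}
Since $\Delta t=(t-s)\mu$, the Cauchy--Schwarz inequality gives the first of the following estimates, and \eqref{parts} gives the second:
\begin{equation}\label{est2}
\int|\Delta t|\le\sqrt{2EE''},\qquad \int q\big(\nabla'(t-s)\big)\le5E''.
\end{equation}

\smallskip\noindent\textbf{Step 2: positive forms on a ruled surface.}
Let $p:S\to\Sigma$ be the ruled surface obtained by adding a section $\Sigma_\infty$ at infinity to the total space of $M$. Let $\Sigma_0$ be the zero section, and let $w$ be the tautological holomorphic section of $p^*M$ on $S\setminus\Sigma_\infty$. We omit $p^*$ from the notation for forms and sections. For $0\le j\le n$ set
\[
\zeta=w-t_j,\qquad \rho=|\zeta|^2+r^2,\qquad \Theta_j=c_1(M)+dd^c\log\rho.
\]
In a local holomorphic frame of squared norm $h$, with fiber coordinate $v=1/w$ near $\Sigma_\infty$, we have $\rho=|v|^{-2}(h|1-vt_j|^2+r^2|v|^2)$. Thus $\Theta_j$ extends to a smooth closed form on $S$. By the Poincar\'e--Lelong formula its class is $\Sigma_\infty+p^*M=\Sigma_0$.

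Put $\xi_j=\nabla'\zeta$ and $b=\nabla''\zeta=-\nabla''t_j$. Then $\partial\rho=\bar\zeta\xi_j+\zeta\bar b$. The inequality $q(x+y)\le(1+\lambda)q(x)+(1+\lambda^{-1})q(y)$, with $\lambda=r^3/|\zeta|^2$, gives
\[
q(\partial\rho)\le(|\zeta|^2+r^3)\,q(\xi_j)+(|\zeta|^2+r^{-3}|\zeta|^4)\,q(b).
\]
Now use $dd^c\log\rho=\rho^{-1}dd^c|\zeta|^2-\rho^{-2}q(\partial\rho)$ and \eqref{bochner}. We obtain
\[
\Theta_j\ge\frac{r^2-r^3}{\rho^2}\,q(\xi_j)-\frac{1}{r^3}\,q(b)+\frac{r^2}{\rho}\,c_1(M)-\frac{2|\zeta|}{\rho}\,|\Delta t_j|.
\]
Set $\Phi_j=r^2\rho^{-2}q(\xi_j)$. This is a semipositive form with integral one on each fiber. Since $2|\zeta|/\rho\le1/r$ and $r^2\rho^{-1}c_1(M)\ge-e''$, we have
\[
\Theta_j\ge(1-r)\Phi_j-\big(r^{-3}q(\nabla''t)+e''+r^{-1}|\Delta t|\big).
\]
The term in parentheses is a continuous form on $\Sigma$. By \eqref{est1} and \eqref{est2}, it is bounded above by a smooth area form $\eta$ whose integral $a$ is rational and satisfies
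\begin{equation}\label{a}
a\le\big(r+4r^{-3}\sqrt\delta\,\big)E.
\end{equation}
The form $\Omega_j=\Theta_j+\eta$ is closed and semipositive on $S$, and $\Omega_j\ge(1-r)\Phi_j$. Its class is $\Sigma_0+aF$, where $F$ is a fiber.

\smallskip\noindent\textbf{Step 3: applying the hypothesis.}
Let $Y$ be the fiber product of $n+1$ copies of $S$ over $\Sigma$. It is a projective manifold of dimension $n+2$, and we again write $p$ for its projection to $\Sigma$ and $F$ for a fiber. We pull back $\Omega_j$, $\Phi_j$ and $\xi_j$ from the $j$th factor. Let $H_j$ and $H_j^\infty$ be the preimages of $\Sigma_0$ and $\Sigma_\infty$ from that factor.

Let $Y^\circ\subset Y$ be the complement of the zero section in the total space of $M^{\oplus(n+1)}$, and define
\[
\pi:Y^\circ\to\PP^n,\qquad \pi(w_0,\dots,w_n)=[w_0:\dots:w_n].
\]
The $w_j$ extend to holomorphic sections of $N=p^*M+\sum_jH_j^\infty$. So for an irreducible curve $\Gamma\subset Y$ meeting $Y^\circ$, the hypothesis on $\gamma$ gives
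\[
\int_{\Gamma\cap Y^\circ}\pi^*\gamma\le\deg\pi_*\Gamma\le N\cdot\Gamma.
\]
This applies to a general complete intersection of $n+1$ very ample divisors.

Add a small rational multiple of a Hodge form to each $\Omega_j$. Apply Lemma \ref{average} to the resulting K\"ahler forms, and test against $\chi\,\pi^*\gamma$, where $0\le\chi\le1$ is smooth with compact support in $Y^\circ$. Then let the multiple tend to zero and let $\chi$ increase to one. We get
\[
\int_{Y^\circ}\Omega_0\wedge\dots\wedge\Omega_n\wedge\pi^*\gamma\le N\cdot\prod_{j=0}^n(H_j+aF)=\deg M+(n+1)a.
\]
For the equality we used $F^2=0$ and $H_j\cdot H_j^\infty=0$. Since $\deg M\le E$, we conclude that
\begin{equation}\label{upper}
(1-r)^{n+1}I\le E+(n+1)a,\qquad\text{where}\quad I=\int_{Y^\circ}\Phi_0\wedge\dots\wedge\Phi_n\wedge\pi^*\gamma.
\end{equation}

\smallskip\noindent\textbf{Step 4: estimating $I$ from below.}
For $w\in\mathbb{C}^{n+1}\setminus\{0\}$ and $v\in\mathbb{C}^{n+1}$, let $G(w,v\,dz)$ be the pullback of $\gamma$ at $z=0$ under $z\mapsto[w+zv]$. It is a semipositive Hermitian form in $v$. It is unchanged if $w$ and $v$ are rescaled together, or if a multiple of $w$ is added to $v$. Hence $G(w,\alpha)$ is a well-defined $2$-form at $x\in\Sigma$ whenever $w\in M_x^{\oplus(n+1)}$ is non-zero and $\alpha$ is a $(1,0)$-form at $x$ with values in $M_x^{\oplus(n+1)}$. In this notation
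\[
G(s,\nabla's)=(\partial f)^*\gamma\ge f^*\gamma.
\]

At a point $w\in Y^\circ$, the common kernel of $\xi_0,\dots,\xi_n$ is the complex line on which $\nabla'w=\nabla't$. It projects isomorphically to the tangent line of $\Sigma$, and $\pi^*\gamma$ restricts on it to $G(w,\nabla't)$. Integrating along the fibers gives
\[
I=\int_\Sigma\int G(t+\zeta,\nabla't)\,d\lambda_r(\zeta).
\]
Here $\lambda_r$ is the product of the probability measures
\[
\frac{r^2}{(|\zeta_j|^2+r^2)^{2}}\,\frac{i}{2\pi}\,d\zeta_j\wedge d\bar\zeta_j,\qquad 0\le j\le n.
\]
The set where $|\zeta_j|^2\le r$ for all $j$ has measure $(1+r)^{-(n+1)}\ge(1-r)^{n+1}$.

Let $\Sigma'\subset\Sigma$ be the set where $|t-s|^2\le r$. Over $\Sigma'$, and for $\zeta$ in the set just described, the vector $w=t+\zeta$ satisfies $|w-s|\le(1+\sqrt{n+1})\sqrt r\le\frac12$. The Hermitian forms $G(w,\cdot)$ are bounded and Lipschitz in $w$ on this range. Therefore
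\begin{align*}
G(w,\nabla't)&\ge(1-r)\,G(w,\nabla's)-r^{-1}G\big(w,\nabla'(t-s)\big)\\
&\ge(1-r)\,G(s,\nabla's)-C\sqrt r\,e'-Cr^{-1}q\big(\nabla'(t-s)\big).
\end{align*}
On the complement of $\Sigma'$, \eqref{est1} gives
\[
\int_{\Sigma\setminus\Sigma'}G(s,\nabla's)\le C\int_{\Sigma\setminus\Sigma'}\mu\le Cr^{-1}E''.
\]
The integrand of $I$ is non-negative, so these estimates and \eqref{est2} yield
\begin{equation}\label{lower}
I\ge(1-r)^{n+2}\int_\Sigma f^*\gamma-C\sqrt r\,E-Cr^{-1}E''.
\end{equation}

Combining \eqref{a}, \eqref{upper} and \eqref{lower}, we find
\[
(1-r)^{2n+3}\int_\Sigma f^*\gamma\le\big(1+C\sqrt r+Cr^{-3}\sqrt\delta\,\big)E.
\]
The proposition follows by choosing first $r$ and then $\delta$ sufficiently small.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main2}]
Suppose that $T\notin\CI_1(\OO(1))$. This set is compact, and it is convex by Theorem \ref{convex}. By the Hahn--Banach theorem there are a smooth real $(1,1)$-form $\gamma$ and a constant $\kappa$ such that
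\[
\langle R,\gamma\rangle\le\kappa<\langle T,\gamma\rangle\qquad\text{for all }R\in\CI_1(\OO(1)).
\]
All these currents have degree one. After adding a multiple of $\FS$ to $\gamma$ and rescaling, we may therefore assume that $\gamma>0$ and $\kappa=1$.

By Theorem \ref{main}(1), the current $[Z]/\deg Z$ lies in $\CI_1(\OO(1))$ for every irreducible curve $Z$. So $\gamma$ satisfies the hypothesis of Proposition \ref{transfer}. The maps of Lemma \ref{surfaces} have $E''(f_j)/E(f_j)\to0$. Hence for every $\epsilon>0$,
\[
\langle T,\gamma\rangle=\lim_{j\to\infty}\frac1{m_j}\int_{\Sigma_j}f_j^*\gamma\le(1+\epsilon)\lim_{j\to\infty}\frac{E(f_j)}{m_j}=1+\epsilon.
\]
This contradicts $\langle T,\gamma\rangle>1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{local}]
Let $B$ be the unit ball, and choose concentric balls $B\Subset B_1\Subset B_2$ in the domain of $T$. Write $T=dd^c\Psi$ on $B_2$ with $\Psi$ smooth and real. Let $\chi$ be a cutoff function with compact support in $B_2$ which equals one near $\overline{B_1}$. A regularized maximum of $\log(1+|z|^2)$ and a suitable constant gives a smooth closed semipositive $(1,1)$-form $\beta$ on $\PP^n$ which vanishes on $B$ and equals $\FS$ outside $B_1$.

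For large $A$, the form $dd^c(\chi\Psi)+A\beta^{n-1}$ is closed, positive and non-zero on $\PP^n$, and it equals $T$ on $B$. After rescaling, Theorem \ref{main2} writes it as a weak limit of $(n-1)$st powers of K\"ahler forms. Take the $u_j$ to be potentials of these forms on $B$.
\end{proof}

\end{document}
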